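\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\T}{\mathsf T}
\newcommand{\err}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}

\title[Singularities at a boundary without curvature]
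{Propagation of singularities at a boundary without curvature:
optimal Sobolev range and wave observability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Melrose--Sj\"ostrand theorem states that the singularities of a wave
subject to the Dirichlet condition travel along generalized
bicharacteristics. The very definition of these curves involves the
curvature of the boundary. We prove this theorem for a metric and a boundary
of class $C^r$, for every $r>1$; both may depend on time. For a finite energy
solution and $s<r$, the $H^s$ wave front set is a union of rays, which the
boundary may push but never pull. This range of $s$ is optimal. At the energy
level, the same argument gives the Bardos--Lebeau--Rauch observability theorem
for $C^1$ metrics in $C^{1,\alpha}$ domains, for every $\alpha>0$. The proof
combines a commutator estimate in which the normal is never differentiated
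with a viability argument for a differential inclusion.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Geometrical optics describes high frequency waves by means of rays. At a
boundary, a ray is reflected if it arrives transversally. It may glide along a
convex wall, and it does not creep into the shadow of an obstacle. Melrose and
Sj\"ostrand \cite{MS} proved that wave front sets obey these laws if the metric
and the boundary are smooth; see also \cite[Chapter~24]{H3}. Bardos, Lebeau,
and Rauch \cite{BLR} built on this theorem to show that waves are observable
from any region that meets all rays. This is the geometric control condition
(GCC).

Away from the boundary the required regularity is well understood. Sobolev
singularities propagate for $C^r$ coefficients, $r>1$; see Taylor
\cite[Section~3.11]{Taylor}, Smith \cite{Smith}, and Rozendaal \cite{Roz}. At a
boundary, results with limited smoothness were obtained in connection with
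nonlinear problems by Sabl\'e-Tougeron \cite{ST}, Leichtnam \cite{Lei}, and Xu
\cite{Xu}. Vasy \cite{Vasy} treated corners with smooth faces, with a class of
rays that allows creeping. The lowest regularity has been reached for
semi-classical measures, which only see the energy level. G\'erard and
Leichtnam \cite{GL} derived their transport equation in $W^{2,\infty}$ domains.
Burq \cite{Burq} proved observability under GCC for $C^2$ metrics in $C^3$
domains. Burq, Dehman, and Le Rousseau \cite{BDLR1,BDLR2} lowered this to $C^1$
metrics in $C^2$ domains and small perturbations of these; see also \cite{BS}.
In these works the analysis of glancing rays uses two derivatives of the
boundary at least, since curvature is what separates gliding from diffraction.
Yet the law of reflection only involves the normal.

Here we show that curvature is not needed, even above the energy level. For a
metric and a boundary of class $C^r$, $r>1$,
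\begin{center}
\emph{singularities follow the rays of geometrical optics\\
at every Sobolev order below $r$.}
\end{center}
At higher orders this is false. The proof has two ingredients.
\begin{itemize}
\item A commutator estimate for the extension by zero of the solution
(Theorem~\ref{thm:comm}). Its test symbols are smooth on the ambient phase
space and are only asked to be monotone under reflection.
\item A description of rays as solutions of a differential inclusion with
bounded right-hand side. To show that a closed set is a union of rays, it then
suffices to examine the smooth hypersurfaces that touch it
(Lemma~\ref{lem:viab}).
\end{itemize}

\subsection{Operators, domains, and solutions}
Let $X\subset\R^n$ be open, $n\ge2$. With the summation convention, set
\[
P=-\partial_j g^{jk}\partial_k+m^j\partial_j+m^0,\qquad
p(y,\eta)=g^{jk}(y)\eta_j\eta_k,\qquad \cL=\{y\in X;\ Z(y)\ge0\}.
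\]
For $r\notin\mathbb N$, $C^r$ denotes the H\"older class.

\begin{assumption}\label{ass}
One has $r>1$. The matrix $(g^{jk})$ is real, symmetric, invertible, and of
class $C^r$. The $m^j$ are complex functions of class $C^{r-1}$. The real
function $Z$ is of class $C^r$, and $p(y,dZ)>0$ on $\partial\cL=\{Z=0\}$.
\end{assumption}

The main example is the wave operator of a Lorentzian metric in a region with
timelike boundary. A \emph{Dirichlet solution} is a function
$u\in H^1_{\rm loc}(X)$ with
\[
\supp u\subset\cL,\qquad Pu=0\ \text{ in }\{Z>0\}.
\]
Solutions are thus extended by zero, and the Dirichlet condition is contained
in the requirement $u\in H^1_{\rm loc}(X)$. We denote by
$\WF^s(u)\subset T^*X\setminus0$ the usual Sobolev wave front set of this
extension, and we set
\[
\Sigma=\{(y,\eta)\in T^*X\setminus0;\ y\in\cL,\ p(y,\eta)=0\}.
\]

\subsection{Interior and boundary observability}\label{sec:obs}
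Let $\M$ be a compact connected domain with nonempty $C^r$ boundary in a smooth
manifold. Let $\mathsf g$ be a Riemannian metric and $\kappa$ a positive
function, both at least Lipschitz near $\M$. Consider
\begin{equation}\label{eq:wave}
\partial_t^2u-\kappa^{-1}\operatorname{div}_{\mathsf g}(\kappa\nabla_{\mathsf g}u)=0
\ \text{ in }\R\times\M,\qquad u=0\ \text{ on }\R\times\partial\M,
\end{equation}
with conserved energy
$\mathcal E(u)=\frac12\int_\M(|\partial_tu|^2+|\nabla_{\mathsf g}u|^2)\kappa\,
d\mathrm{vol}_{\mathsf g}$. In a chart, after multiplication by
$\kappa(\det\mathsf g)^{1/2}$, the operator has the form $P$ with $m^j=0$, and
$\cL=\R\times\M$. Let $\omega\subset\M$ and $\Gamma\subset\partial\M$ be
relatively open. Observability in time $T$ from $\omega$, respectively from
$\Gamma$, means that all finite energy solutions satisfy
\[
\mathcal E(u)\le C\|\partial_tu\|_{L^2(]0,T[\times\omega)}^2,
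\quad\text{respectively}\quad
\mathcal E(u)\le C\|\partial_{\mathsf n}u\|_{L^2(]0,T[\times\Gamma)}^2 .
\]

\subsection{Main results and open questions}
Rays are introduced in Definition~\ref{def:ray}. If the boundary is $C^2$ they
are generalized bicharacteristics in the usual sense
(Proposition~\ref{prop:rays}).

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold, let $u$ be a Dirichlet solution, and let $s<r$.
Above $\{Z>0\}$ one has $\WF^s(u)\subset\Sigma$. Every point of
$\WF^s(u)\cap\Sigma$ lies on a maximal ray $\gamma$ such that
$\gamma\cap\Sigma\subset\WF^s(u)$.
\end{theorem}

The proof is local, so the result also holds on manifolds. Nothing is assumed
on the convexity of the boundary, on its order of contact with
bicharacteristics, or on the uniqueness of rays. For smooth data one recovers
the Sobolev form of the Melrose--Sj\"ostrand theorem for $H^1$ solutions.

\begin{remark}[optimality]\label{rem:sharp}
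The statement fails for every $s>r$, and for $s=r$ if $r\notin\mathbb N$.
Indeed, for such $s$ a lacunary series gives $\Phi\in C^r(\R)$ with $\Phi'>0$
and $\Phi\notin H^s_{\rm loc}$. Take
\[
P=\partial_t^2-\Delta_x,\qquad Z=t+x_1-\Phi(t-x_1),\qquad u=\max(Z,0).
\]
Then $p(dZ)=4\Phi'>0$ and $u$ is a Dirichlet solution. Above $\{Z>0\}$, the set
$\WF^s(u)$ is nonempty and only contains multiples of $dt-dx_1$. A ray through
such a point meets the boundary transversally. On the other side of this
reflection its covector is a multiple of $dt+dx_1$.
\end{remark}

The second result concerns the energy level, where a $C^1$ metric suffices.

\begin{theorem}\label{thm:obs}
Let $\partial\M$ be of class $C^r$, $r>1$, and let $\kappa,\mathsf g$ be of
class $C^1$. Suppose that $(\omega,T_0)$, respectively $(\Gamma,T_0)$, satisfies
GCC (Definition~\ref{def:gcc}), and let $T>T_0$. Then \eqref{eq:wave} is
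observable in time $T$ from $\omega$, respectively from $\Gamma$. The same holds
for all Lipschitz coefficients sufficiently close to $(\kappa,\mathsf g)$ in
$W^{1,\infty}$.
\end{theorem}

For $r=2$ this is the observability result of \cite{BDLR1,BDLR2}; our proof
uses neither the measure equation nor the support theorem of these articles.
Exact controllability follows by the usual duality.

We do not reach the endpoint $r=1$. The argument needs a power of the
wavelength to spare, and we do not know whether Theorem~\ref{thm:obs} holds in
all $C^1$ domains in every dimension. The Neumann condition, for which the
boundary term of the commutator has no sign, is not treated either.

\subsection{Method of proof and outline}
Flattening a $C^r$ boundary produces $C^{r-1}$ coefficients. This costs one
derivative, and for $r<2$ it destroys the Hamiltonian vector field. We compute
commutators in the original coordinates instead. The boundary then enters only
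through the trace of $Au$, where $A$ is a pseudo-differential operator at
frequency $1/h$.

To compute this trace we smooth the boundary at the scale $h^{1-\eps}$ and
flatten the smoothed boundary. Its curvature is large, but small compared with
$1/h$, so a symbolic calculus is available. Dividing the symbol of $A$ by $p$
to high order, we express the trace in terms of the normal derivative of $u$.
The leading term only involves the normal. The smoothing error has size
$h^{r(1-\eps)}$, which accounts for the range $s<r$. The extension by zero and
the division by $p$ are ideas of \cite{GL}, also central in \cite{BDLR1}. The
smoothing of coefficients is classical \cite{Taylor}.

Section~\ref{sec:geom} contains the geometry and Section~\ref{sec:red} the
semi-classical setting. In Section~\ref{sec:prop} we state the commutator
estimate and deduce both theorems from it. The estimate is proven in
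Sections~\ref{sec:I} and~\ref{sec:II}.

\section{Geometry}\label{sec:geom}
In this section $g^{jk}$ and $Z$ need only be $C^1$.

\subsection{The characteristic set at the boundary}
Consider the continuous vector fields
\[
H_p=\nabla_\eta p\cdot\nabla_y-\nabla_yp\cdot\nabla_\eta,\qquad
N=\nabla Z\cdot\nabla_\eta .
\]
Above $\partial\cL$, let $\pi$ be the restriction of covectors to
$T\partial\cL$. Its fibers are the integral lines of $N$. On each of them $p$ is
a quadratic polynomial with positive leading coefficient. A point of
$T^*\partial\cL\setminus0$ is \emph{elliptic}, \emph{glancing}, or
\emph{hyperbolic} if this polynomial has zero, one, or two real roots. We use
the same names for the roots. In the hyperbolic case they are denoted by
$\rho^\pm$, with $\pm H_pZ(\rho^\pm)>0$; note that $H_pZ=Np$. We call the
segment $[\rho^-,\rho^+]$ a \emph{chord}. Let $\hat\Sigma$ be the union of
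$\Sigma$ and all chords. For any set $K\subset T^*X$, we write $\pi K$ for the
image of the part of $K$ that lies above $\partial\cL$.

\subsection{Rays and generalized bicharacteristics}
For $\rho\in\hat\Sigma$ set
\[
F(\rho)=\begin{cases}
\{H_p(\rho)\}&\text{if }Z>0,\\
\{N(\rho)\}&\text{if }Z=0,\ p<0,\\
\text{the segment }[H_p(\rho),N(\rho)]&\text{if }Z=0,\ p=0.
\end{cases}
\]
This map has a closed graph over $\hat\Sigma$.

\begin{definition}\label{def:ray}
A \emph{ray} is a locally Lipschitz curve $\gamma$ in $\hat\Sigma$ such that
$\dot\gamma\in F(\gamma)$ almost everywhere. One then has
\[
\dot\gamma=(1-\iota)H_p+\iota N,\qquad 0\le\iota\le1,
\]
and the integral of $\iota$ is called the \emph{impulse}. A ray is
\emph{maximal} if it is defined on an open interval and cannot be extended.
\end{definition}

Changing $Z$, or multiplying $p$ by a positive function, only reparametrizes
rays. Creeping is excluded by the sign of $\iota$. The definition follows the
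dynamics of unilateral constraints \cite{Sch} and the view of billiard
trajectories as characteristics of a nonsmooth hypersurface \cite{AO}.

\begin{proposition}\label{prop:rays}
Let $\gamma$ be a maximal ray.
\begin{enumerate}
\item If $\gamma$ meets a chord, it reaches $\rho^-$ from $\{Z>0\}$, runs along
the chord, and leaves from $\rho^+$ into $\{Z>0\}$.
\item Let $Z\in C^2$, and use a primitive of $1-\iota$ as parameter. At a
glancing point, $\gamma$ is then differentiable, with derivative
$H_p+\max(0,-H_p^2Z)\,N/(2p(dZ))$. Hence $\gamma$ is a generalized
bicharacteristic in the sense of \cite{MS,BDLR1}.
\item In the setting of Section~\ref{sec:obs}, $t$ takes all real values on
$\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $w=H_pZ$. Along $\gamma$ one has $\dot Z=(1-\iota)w$. If $Z=0$ and
$w\neq0$ on an interval, then $\iota=1$ there and $\gamma$ moves along a chord.
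Since $Z\ge0$, this gives (1).

For (2), let $\varsigma$ be the new parameter, with $\varsigma=0$ at the
glancing point. Let $k$ be the value of $-H_p^2Z$ there. One has
$\dot w=(1-\iota)H_p^2Z+2\iota\,p(dZ)$. If $k<0$, then $w$ is strictly
increasing. Hence $Z>0$ for small $\varsigma\ne0$, and the derivative is $H_p$.
Let $k\ge0$. Outside the chords $\iota w=0$ almost everywhere, and $w^2$ takes
the same value at both ends of a chord. Thus $E=w^2/2+kZ$ satisfies
\[
dE/d\varsigma=(H_p^2Z+k)w=o(1)E^{1/2}.
\]
This yields $w=o(\varsigma)$. By the formula for $\dot w$, the impulse is
$k\varsigma/(2p(dZ))+o(\varsigma)$.

For (3), write $\eta=(\tau,\xi)$. Here $\tau\neq0$ is constant and
$|\xi|\le|\tau|$, so $\gamma$ is defined on $\R$. Let $Y$ be a smooth spatial
vector field with $YZ\ge1$ on $\partial\M$. The function $\langle\xi,Y\rangle$
is bounded on $\gamma$ and its derivative is at least $\iota-C(1-\iota)$. Hence
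$\int(1-\iota)$ diverges at both ends. Finally, $\dot t$ has a fixed sign and
$|\dot t|\ge c(1-\iota)$.
\end{proof}

\subsection{Geometric control conditions}
\begin{definition}\label{def:gcc}
The pair $(\omega,T)$ satisfies GCC if every maximal ray has a point above
$]0,T[\times\omega$. The pair $(\Gamma,T)$ satisfies GCC if every maximal ray
receives a positive impulse above $]0,T[\times\Gamma$.
\end{definition}

A piece of ray without impulse is an integral curve of $H_p$ that stays above
$\cL$. It therefore contains no boundary escape point in the sense of
\cite{BDLR1}. With Proposition~\ref{prop:rays}, this shows that for a $C^2$
boundary the conditions of \cite{BDLR1} imply ours.

\subsection{Invariant sets}
The next lemma is a form of the viability theorem \cite{Had}; for vector fields
it goes back to \cite{Bony}. We include the proof by proximal aiming of
\cite[Chapter~4]{CLSW}.

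\begin{lemma}\label{lem:viab}
Let $K\subset\R^m$ be locally closed. Let $F_K$ be a locally bounded map from
$K$ to the nonempty convex compact subsets of $\R^m$, with graph closed in
$K\times\R^m$. Suppose that whenever a smooth function $\psi$ has a strict local
maximum on $K$ at $\rho$, some $Y\in F_K(\rho)$ satisfies $Y\psi=0$. Then
through each point of $K$ there passes a Lipschitz curve $\gamma$ in $K$,
defined on an open interval, with $\dot\gamma\in F_K(\gamma)$ almost everywhere.
\end{lemma}

\begin{proof}
Let $x_0\in K$ and let $\tau\ne0$ be a small step. Given $x_k$ near $x_0$, let
$\bar x_k$ be a nearest point of $K$. The function $-|x-(x_k+\bar x_k)/2|^2$ has
a strict maximum on $K$ at $\bar x_k$. Hence some $Y_k\in F_K(\bar x_k)$ is
orthogonal to $x_k-\bar x_k$. Set $x_{k+1}=x_k+\tau Y_k$. Then
\[
\operatorname{dist}(x_{k+1},K)^2\le\operatorname{dist}(x_k,K)^2+C\tau^2 .
\]
On a fixed small interval, the polygons so obtained are uniformly Lipschitz and
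stay within $C|\tau|^{1/2}$ of $K$. Let $\tau\to0^+$ and $\tau\to0^-$ along
subsequences. The limits lie in $K$. They solve the inclusion because $F_K$ has
convex values and a closed graph.
\end{proof}

\section{Semi-classical reduction}\label{sec:red}

\subsection{Local setting}
We work near a point of $\partial\cL$. Near an interior point all that follows
applies with the boundary terms deleted. Choose linear coordinates $y=(y',y_n)$
in which $\cL=\{y_n\ge\phi(y')\}$, with $\phi\in C^r$, and take
$Z=y_n-\phi(y')$. Then
\[
\pi(y,\eta)=(y',\eta'+\eta_n\nabla\phi(y')).
\]
Extend $\phi$ and the coefficients to the whole space with bounded norms. Let
$O=O'\times I$ be a small box around the point, with $\phi(O')\Subset I$, on
which $p(y,dZ)\ge c>0$. Multiply $u$ by a cutoff equal to $1$ on $O$. One
obtains
\begin{equation}\label{eq:local}
\begin{gathered}
\supp u\subset\{y_n\ge\phi\},\qquad Pu=v\,\delta_\phi+f,\qquad f=0\ \text{in }O,\\
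\|u\|_{H^1(\R^n)}+\|f\|_{L^2(\R^n)}+\|v\|_{H^{-\sigma}(\R^{n-1})}\le C,
\end{gathered}
\end{equation}
where $\langle v\delta_\phi,w\rangle=\langle v,w(\cdot,\phi(\cdot))\rangle$ and
$\sigma=1/2$. Indeed, an element of $H^{-1}$ supported on the graph vanishes on
the kernel of the trace map $H^1\to H^{1/2}$. Up to a factor, $v$ is the normal
derivative of $u$.

Let $h>0$ be a small parameter. We use \eqref{eq:local} in two cases.
\begin{itemize}
\item[(A)] Assumption~\ref{ass} holds, $u$ does not depend on $h$, and
$0\le\sigma\le1/2$.
\item[(B)] The parameter $h$ runs through a sequence, and $u,v,f,g$ depend on
$h$. One has $m^j=0$, $1<r\le3/2$, $\sigma=0$, and $\|u\|_{L^2}\le Ch$. The real
symmetric matrices $g$ converge in $W^{1,\infty}$ to a matrix with uniformly
continuous gradient, invertible on $\overline O$. The symbol $p$ and the
geometry are those of this limit.
\end{itemize}

\subsection{Smoothing}
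Fix $r'\in]1,r[$ and $\eps\in]0,1/2[$ with $r(1-\eps)-\eps\ge r'$. Set
\begin{equation}\label{eq:par}
\ell=h^{1-\eps},\quad \hbar=h^\eps,\quad \err=\ell^rh^{-\sigma},
\quad\text{so that}\quad \ell^r/h\le\hbar,\quad \hbar^{-1}\err\le h^{r'-\sigma}.
\end{equation}
Mollify $\phi,g,m$ at the scale $\ell$, with a real kernel whose moments of
order $1,\dots,\lfloor r\rfloor$ vanish. Subtract $C\ell^r$ from the first
function. This gives $\phi_\ell,g_\ell,m_\ell$ with
\begin{equation}\label{eq:gap}
0\le\phi-\phi_\ell\le C\ell^r,\qquad |\nabla(\phi-\phi_\ell)|\le C\ell^{r-1}.
\end{equation}
The derivatives of order $k$ of $\nabla\phi_\ell$, $\nabla g_\ell$, $m_\ell$ are
$O(\ell^{-k})$. Set
\[
\tilde P_0=hD_jg_\ell^{jk}hD_k,\quad \tilde p=g_\ell^{jk}\eta_j\eta_k,\quad
p_1=im_\ell^j\eta_j+hm^0_\ell,\quad \tilde P=\tilde P_0+hp_1(y,hD).
\]
Denote by $H_h^k$ the space with norm $\|\jp{hD}^k\cdot\|$; unmarked norms are
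$L^2$ norms. Since $u$ is bounded in $H^1$, one has
\begin{equation}\label{eq:smooth}
\tilde Pu=h(hv\,\delta_\phi+hf+R),\qquad
\|R\|_{H_h^{-1}}\le\begin{cases}C\ell^r&\text{in case (A)},\\
C\ell&\text{in case (B)},\end{cases}
\end{equation}
where $hR=(\tilde P-h^2P)u$.

Set $z=y_n-\phi_\ell(y')$. The variables dual to $(y',z)$ are
$\theta=\eta'+\eta_n\nabla\phi_\ell$ and $\zeta=\eta_n$. On $O$,
\[
\tilde p=G\big((\zeta-\zeta_0)^2-\Delta\big),
\]
where $G\ge c>0$, $\zeta_0$ is linear in $\theta$, and $\Delta$ is a uniformly
nondegenerate quadratic form in $\theta$. Put $\tilde N=\partial_\zeta$. In the
original coordinates, $H_{\tilde p}\to H_p$ and $\tilde N\to N$ locally
uniformly as $h\to0$. Where $z=0$ and $\Delta>0$, set
$\zeta^\pm=\zeta_0\pm\sqrt\Delta$ and, for a function $a$ on phase space,
\begin{equation}\label{eq:J}
Ja(y',\theta)=\frac{a|_{\zeta=\zeta^+}-a|_{\zeta=\zeta^-}}{G\,(\zeta^+-\zeta^-)} .
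\end{equation}
Thus $G\,Ja$ is the mean of $\tilde Na$ over a chord of the smoothed problem.

\subsection{Semi-classical operators and regular points}
We write $\Op(a)=a(y,hD)$, on $\R^n$ and on $\R^{n-1}$. For an order function
$w(\eta)$, let $\mathcal S(w)$ be the class of symbols with
\[
|\partial_y^\alpha\partial_\eta^\beta a|\le C_{\alpha\beta}\,\ell^{-|\alpha|}w(\eta).
\]
The dilation $y=\ell Y$ turns it into the standard class of
\cite[Chapter~4]{Zw}, with semi-classical parameter $\hbar$. We thus have $L^2$
bounds, expansions of products and adjoints in powers of $\hbar$, and the sharp
G\aa rding inequality: $\Re\Op(a)\ge-C\hbar$ if $0\le a\in\mathcal S(1)$. Each
bound involves finitely many seminorms.

We measure sizes with two classes $\I\subset\I^-$ of nonnegative functions of
$h$. In case (A), set
\[
\I_s=\Big\{k;\ \int_0^1h^{-2s}k(h)^2\,\frac{dh}h<\infty\Big\},
\]
and take $\I=\I_s$, $\I^-=\I_{s'}$ with $s'\le s$. In case (B), take $\I=o(h)$
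and $\I^-=O(h)$.

\begin{definition}
A point of $T^*O\setminus0$ is \emph{regular} if $\|\Op(a)u\|\in\I$ for some
$a\in C_c^\infty$ that does not vanish at this point. A point of
$T^*O'\setminus0$ is \emph{regular} if the same holds with $hv$ in place of $u$.
\emph{Weakly regular} points are defined likewise with $\I^-$.
\end{definition}

Here and below, elements of $C_c^\infty$ do not depend on $h$. Regular points
form open sets. By the elliptic parametrix, the defining bound holds for every
$a\in C_c^\infty$ supported in regular points. In case (A), a Littlewood--Paley
decomposition shows that the regular points are those outside $\WF^s(u)$,
respectively outside $\WF^{s-1}(v)$.

\section{The commutator estimate and proof of the main results}\label{sec:prop}

\subsection{The commutator estimate}
\begin{theorem}\label{thm:comm}
There exists $\delta>0$, depending only on $n,r,\eps$, such that the following
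holds in case (B), and in case (A) if $s\le s'+\delta$ and $s<r'-\sigma$.
\begin{enumerate}
\item A weakly regular elliptic point of $T^*O'\setminus0$ is regular. A point
$\rho\in T^*O$ with $p(\rho)\ne0$ is regular if it is not above $\partial\cL$,
or if $\pi\rho$ is weakly regular.
\item Let $a,a_0,a_1\in C_c^\infty(T^*O\setminus0)$ and
$c_0,c_1\in C_c^\infty(T^*O'\setminus0)$ be real. Suppose that their supports
and $\pi\supp a$ consist of weakly regular points, and that $\supp a_1$ and
$\supp c_1$ consist of regular points. Suppose that for small $h$
\begin{align}
H_{\tilde p}a+2a\Im p_1+a_0^2&\le a_1^2,\label{eq:int}\\
Ja+c_0^2&\le c_1^2\quad\text{on }\{\Delta>0\}.\label{eq:bd}
\end{align}
Then the points where $a_0\neq0$ and those where $c_0\ne0$ are regular.
\end{enumerate}
\end{theorem}

The proof occupies Sections~\ref{sec:I} and~\ref{sec:II}.

\subsection{One step of propagation}
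Let $S$ be the set of points of $\Sigma\cap T^*O$ that are not regular. Consider
the following two properties.
\begin{itemize}
\item[(a)] The elliptic points of $T^*O'\setminus0$ and the points of
$\pi((\Sigma\cap T^*O)\setminus S)$ are regular.
\item[(b)] Each point of $S$ lies on a ray $\gamma$, maximal in $T^*O$, with
$\gamma\cap\Sigma\subset S$. Moreover, $\iota=0$ almost everywhere on the set
where $\pi\gamma$ is regular.
\end{itemize}
Denote by $S^-$, (a$^-$), (b$^-$) the same set and properties with ``weakly
regular'' in place of ``regular''. Note that $S^-\subset S$.

\begin{proposition}\label{prop:step}
Under the conditions of Theorem~\ref{thm:comm}, {\rm(a$^-$)} and {\rm(b$^-$)}
imply {\rm(a)} and {\rm(b)}.
\end{proposition}

\begin{proof}
Set $\chi(t)=e^{Mt-1/t}$ for $t>0$ and $\chi(t)=0$ otherwise. One has
$\chi'\ge M\chi$. All cutoffs $\vartheta$ below take values in $[0,1]$.

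\smallskip\emph{Step 1: property {\rm(a)}.} Elliptic points are covered by
(a$^-$) and Theorem~\ref{thm:comm}(1). Let $\rho=(y^0,\eta^0)\in\Sigma\setminus S$
lie above $\partial\cL$. Take a ball $B$ of regular points around $\rho$. By
(a$^-$), we may assume that $\pi B$ is weakly regular. For any real
$a\in C_c^\infty(B)$, inequality \eqref{eq:int} holds with $a_0=0$ and a large
$a_1\in C_c^\infty(B)$. It thus suffices to find $a$ such that, for small $h$,
one has $Ja\le0$ everywhere and $Ja\le-c<0$ near $\pi\rho$.

If $\rho=\rho^\pm$ is hyperbolic, take $a=\mp\vartheta$, where $\vartheta$ is a
cutoff at $\rho$ with small support. If $\rho$ is glancing, set
$\Theta\eta=\eta'+\eta_n\nabla\phi(y^{0\prime})$ and
\[
a=\vartheta_1(y)\vartheta_2(\eta_n)\chi(\psi),\qquad
\psi=\mu(1-\eta_n+\eta_n^0)-|\Theta(\eta-\eta^0)|^2 .
\]
Here $\vartheta_1,\vartheta_2$ are cutoffs equal to $1$ near $y^0,\eta_n^0$.
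Choose $\supp\vartheta_2$, then $\mu>0$, then $\supp\vartheta_1$ small. Then
$\supp a\subset B$. For small $h$, the chords that meet $\supp a$ are so close
to $\rho$ that $\vartheta_2=1$ on them. As $N\psi=-\mu$ at $y^0$, one also has
$\tilde N\psi\le-\mu/2$ on $\supp a$. This gives the required signs.

\smallskip\emph{Step 2: touching $S$.} Let $W$ be the open subset of
$T^*O\setminus0$ obtained by removing the points above $\partial\cL$ whose image
by $\pi$ is not regular. Let $\rho\in S\setminus S^-$. Suppose that a smooth
function $\psi$ has a strict local maximum on $S$ at $\rho$, and that
$\varsigma H_p\psi(\rho)<0$ for a sign $\varsigma$. We claim that each of the
following is impossible:
\begin{itemize}
\item[(i)] $\rho\in W$;
\item[(ii)] $\rho$ is the hyperbolic point $\rho^{-\varsigma}$ of its chord;
\item[(iii)] $\rho$ is glancing and $\varsigma N\psi(\rho)<0$.
\end{itemize}
We may assume $\psi(\rho)=0$. Take a small closed ball $B$ around $\rho$ such
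that $B$ and $\pi B$ are weakly regular, $\varsigma H_p\psi\le-c<0$ on $B$, and
$\psi<0$ on $B\cap S\setminus\{\rho\}$. Let $\vartheta$ be supported in $B$ and
equal to $1$ on an open ball $B'\ni\rho$. For $\mu>0$ set
\[
a=\varsigma\,\vartheta\,\chi(\psi+\mu),\qquad K_\mu=B\cap\{\psi\ge-\mu\}.
\]
As $\mu\to0$, the set $K_\mu\cap S$ shrinks to $\{\rho\}$. Take $\mu$ so small
that it lies in $B'$. Then the compact set $K_\mu\setminus B'$ is regular.
Indeed, each of its points lies outside $\cL$, where $u=0$, or belongs to
$\Sigma\setminus S$, or is covered by Theorem~\ref{thm:comm}(1). On $B'$, for
large $M$ and small $h$,
\[
H_{\tilde p}a+2a\Im p_1\le-\tfrac c2\,\chi'(\psi+\mu).
\]
Hence \eqref{eq:int} holds with $a_0(\rho)\ne0$ and with $a_1$ supported in
regular points.

We now obtain \eqref{eq:bd} with $c_0=0$. Note that $Ja$ is uniformly bounded.
In case (i), choose $B$ so that $\pi B$ is regular, and take $c_1$ large near
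$\pi B$. In case (ii), choose $B$ so that $\varsigma Np<0$ on it. Only the value
at $\zeta^{-\varsigma}$ then contributes to \eqref{eq:J}, and $Ja\le0$. In case
(iii), choose $B$ so that $\varsigma N\psi<0$ on it. There is an open
neighborhood $Q$ of $\pi\rho$ such that, for small $h$, the chords above $Q$ lie
in $B'$. Thus $Ja\le0$ on $Q$. Decrease $\mu$ so that $\pi(K_\mu\cap S)\subset Q$.
By (a), the compact set $\pi(K_\mu\cap\Sigma)\setminus Q$ is regular. Any
neighborhood of it contains $\supp Ja\setminus Q$ for small $h$. We take $c_1$
large near this set.

In all three cases Theorem~\ref{thm:comm}(2) shows that $\rho$ is regular, a
contradiction.

\smallskip\emph{Step 3: the set $S\cap W$.} Let $\psi$ have a strict local
maximum on $S$ at $\rho\in S\cap W$. Then $H_p\psi(\rho)=0$. If $\rho\notin S^-$
this is (i). If $\rho\in S^-$, the ray given by (b$^-$) is, near $\rho$, an
integral curve of $H_p$ contained in $S$. By Lemma~\ref{lem:viab}, $S\cap W$ is a
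union of open arcs of integral curves of $H_p$. These stay above $\cL$, so
$S\cap W$ contains no hyperbolic point. With (a), it follows that $S$ contains
one end of a chord if and only if it contains the other.

\smallskip\emph{Step 4: property {\rm(b)}.} Let $\hat S$ be the union of $S$ and
the chords with ends in $S$. It is closed in $T^*O\setminus0$, and
$\hat S\cap W=S\cap W$. Set $F_S=\{H_p\}$ on $S\cap W$ and $F_S=F$ elsewhere on
$\hat S$. This map has a closed graph.

Let $\psi$ have a strict local maximum on $\hat S$ at $\rho$. Suppose that
$Y\psi\neq0$ for all $Y\in F_S(\rho)$. By convexity, $\varsigma Y\psi<0$ on
$F_S(\rho)$ for a fixed sign $\varsigma$. The point $\rho$ is not interior to a
chord, since $N\psi$ would vanish there. It is not in $S^-$, since $\psi$ would
be strictly monotone near $\rho$ along the ray given by (b$^-$), which lies in
$\hat S$. By (i) and (iii), $\rho$ is therefore hyperbolic, say $\rho=\rho^\mp$.
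Its chord lies in $\hat S$, so $\pm N\psi(\rho)\le0$ and $\varsigma=\pm$. This
contradicts (ii).

Lemma~\ref{lem:viab} thus applies to $\hat S$ and $F_S$. By Zorn's lemma, each
local solution extends to one that is inextensible in $\hat S$. It is a maximal
ray: a limit at a finite end of its interval would lie in the closed set
$\hat S$, and the solution could be continued from there.
\end{proof}

\subsection{Proof of the propagation theorem}
We prove Theorem~\ref{thm:main}. Given $s_*<r$, choose $r'>s_*$ and decrease
$\delta$ so that $\delta<r'-1$. We are in case (A).

We first reduce to $\sigma=0$. At the level $s'=1-\sigma$ all points are weakly
regular, so (a$^-$) and (b$^-$) hold. Apply Proposition~\ref{prop:step} with
$s=\min(1,1-\sigma+\delta)$. Since $u\in H^1$, the set $S$ is empty. Property
(a) then gives $v\in H^{s-1}_{\rm loc}(O')$. After a further cutoff,
\eqref{eq:local} holds on a smaller box with $\sigma$ replaced by
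$\max(0,\sigma-\delta)$. Finitely many steps lead to $\sigma=0$.

Now start from the level $1$ and apply Proposition~\ref{prop:step} with
increments at most $\delta$. We obtain (b) at the level $s_*$, where
$S=\WF^{s_*}(u)\cap\Sigma\cap T^*O$. This holds near every point of $\cL$. The
local rays extend to maximal ones as in Step~4. The inclusion
$\WF^{s_*}(u)\subset\Sigma$ above $\{Z>0\}$ is given by
Theorem~\ref{thm:comm}(1).\qed

\subsection{Proof of the observability results}
We prove Theorem~\ref{thm:obs}. We may assume $r\le3/2$. For Lipschitz
coefficients, the Dirichlet eigenfunctions $e_\nu$, with eigenvalues
$\lambda_\nu$, are $H^2$ in the interior and $C^1$ up to the boundary
\cite[Theorems~8.8 and 8.34]{GT}. The Rellich identity, with a smooth vector
field transverse to $\partial\M$, thus applies to finite sums of modes. For
every bounded interval $I_0$ it gives
\begin{equation}\label{eq:adm}
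\|\partial_{\mathsf n}u\|^2_{L^2(I_0\times\partial\M)}\le C_{I_0}\,\mathcal E(u),
\end{equation}
uniformly for coefficients near $(\kappa,\mathsf g)$ in $W^{1,\infty}$. By
density, this defines the normal derivative of any finite energy solution. It
also shows that $\partial_{\mathsf n}$ is bounded on the domain of a high power
of the elliptic operator. An eigenfunction that vanishes on $\omega$, or whose
normal derivative vanishes on $\Gamma$, is zero. This is unique continuation for
Lipschitz coefficients \cite[Section~17.2]{H3}, applied in the second case to
the extension by zero.

We use the abstract reduction of \cite{BDLR3}. It states that, given
\eqref{eq:adm} and unique continuation for eigenfunctions, observability in time
$T$ follows from an observability inequality in time $T_0<T$ that is uniform,
for small $h$, over the solutions
\[
u=\sum_{1/4\le h\sqrt{\lambda_\nu}<4}u_\nu e^{it\sqrt{\lambda_\nu}}e_\nu .
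\]
Suppose the theorem fails. Then there are a sequence $h\to0$, coefficients that
tend to $(\kappa,\mathsf g)$ in $W^{1,\infty}$, and solutions of this form with
$\mathcal E(u)=1$ whose observation on $]0,T_0[$ tends to $0$. One has
$\|u(t)\|_{L^2}\asymp h$. By \eqref{eq:adm}, we are in case (B) in every chart.
All points are weakly regular, so Proposition~\ref{prop:step} gives (a) and (b).
The set $S$ does not depend on the chart.

This set is nonempty. Indeed, after a cutoff in $O$, the frequencies above
$\Lambda/h$ contribute at most $Ch/\Lambda$ to $\|u\|$. Time frequencies outside
$[1/(8h),8/h]$ contribute $o(h)$. If $S$ were empty, all remaining points would
be regular, by Theorem~\ref{thm:comm}(1). This would give $u=o(h)$ in
$L^2_{\rm loc}$, which is false.

Hence there is a maximal ray $\gamma$ as in (b). If $\partial_tu\to0$ in
$L^2(]0,T_0[\times\omega)$, no point of $S$ lies above this set, since
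$\tau\ne0$ on $\Sigma$. If $\partial_{\mathsf n}u\to0$ in
$L^2(]0,T_0[\times\Gamma)$, all points of $T^*(]0,T_0[\times\Gamma)\setminus0$
are regular, so $\gamma$ receives no impulse there. In both cases GCC is
contradicted.\qed

\section{Proof of the commutator estimate I: traces}\label{sec:I}

Except in Section~\ref{sec:back}, operators are quantized here in the
coordinates $(y',z)$. This change of variables has Jacobian $1$ and preserves
the spaces $H^k_h$ uniformly. It turns $\tilde P$ into an operator with symbol
in $\tilde p+\hbar\,\mathcal S(\jp{(\theta,\zeta)}^2)$. By \eqref{eq:gap},
\begin{equation}\label{eq:supp}
\supp u\subset\{z\ge0\}.
\end{equation}
Set $\T w=w|_{z=0}$. Fix an integer $N_0$ such that $\hbar^{N_0}\le h^{r+2}$.

\subsection{Moving the source to the smoothed boundary}
On a graph with bounded Lipschitz constant, the trace maps $H_h^2$ to $H^1_h$
with norm $O(h^{-1/2})$. Set $\beta=(\phi-\phi_\ell)/h$. From \eqref{eq:gap} and
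\eqref{eq:local},
\begin{equation}\label{eq:beta}
\|\beta\|_{H^1_h\to H^1_h}\le C\ell^r/h,\qquad
\|hv\|_{H_h^{-1}}\le Ch^{1-\sigma}.
\end{equation}
For a test function $w$, in the original coordinates,
\[
w(\cdot,\phi)-w(\cdot,\phi_\ell)
=\beta\int_0^1(h\partial_nw)(\cdot,\phi_\ell+th\beta)\,dt .
\]
The $H^1_h$ norm of this difference is at most $C\ell^rh^{-3/2}\|w\|_{H_h^3}$.
By duality and \eqref{eq:smooth},
\begin{equation}\label{eq:flat}
\tilde Pu=h\,(hv)\,\delta_{z=0}+h^2f+R',\qquad \|R'\|_{H_h^{-3}}\le Ch^{1/2}\err .
\end{equation}
In case (B) we used that $h^{1/2}\ell\le\ell^r$.

Let $\cA^k$ be the class of symbols in $\mathcal S(\jp\zeta^k)$ for which
$(y',z,\theta)$ stays in a fixed compact set, with $y'\in O'$ and $|z|$ small.
For $a\in\cA^k$, let $\supp'a$ be the closure of the set of points $(y',\theta)$
at which $a(y',0,\theta,\cdot)\not\equiv0$. Let $e\in\cA^{-4}$. Then $\T\Op(e)$
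maps $H_h^{-3}$ to $H^1_h$ with norm $O(h^{-1/2})$, and the support of $e$ stays
away from that of $f$. Hence \eqref{eq:flat} gives
\begin{equation}\label{eq:ebar}
\T\Op(e)\tilde Pu=\Op(e^\natural)hv+O_{H^1_h}(\err),\qquad
e^\natural=\frac1{2\pi}\int_\R e(y',0,\theta,\zeta)\,d\zeta .
\end{equation}

\subsection{Symbol division}
\begin{lemma}\label{lem:trace}
For $a\in\cA^{-2}$ there is $b(y',\theta)=b_0+\hbar b_1$, with
$b_0,b_1\in\mathcal S(1)$ supported in $\supp'a$, such that
\[
\|\T\Op(a)u-\Op(b)hv\|_{H_h^1}\le C\err .
\]
If $a$ is real, then $2\Im b_0=Ja$ on $\{\Delta>0\}$. The constant $C$ and the
seminorms of $b$ of order $k$ are controlled by seminorms of $a$ whose order
depends only on $k,n,r,\eps$.
\end{lemma}

\begin{proof}
Any $w\in C_c^\infty(\R)$ can be written
\[
w(x)=w_0(\Delta)+x\,w_1(\Delta)+(x^2-\Delta)\,w_2(x,\Delta),\qquad x,\Delta\in\R,
\]
with smooth $w_j$ that depend linearly and continuously on $w$
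\cite[Section~7.5]{H1}. For instance, write $w(x)=w_0(x^2)+xw_1(x^2)$ and extend
$w_0,w_1$ to negative arguments by Seeley's operator. Apply this, with
$x=\zeta-\zeta_0$, to $(\zeta-i)^3a$ cut off to a large interval in $\zeta$. As
$\tilde p\ge c\jp\zeta^2$ for large $\zeta$, one obtains
\[
a=q+e\tilde p,\qquad
q=\frac{q_0(y',z,\theta)+q_1(y',z,\theta)\,\zeta}{(\zeta-i)^3}\in\cA^{-2},
\qquad e\in\cA^{-4}.
\]
The division is performed at each fixed $(y',z,\theta)$, so it does not enlarge
$\supp'$.

The operator $(hD_z-i)^{-1}$ is the convolution with
$ih^{-1}e^{-z/h}\mathbf 1_{z>0}$. By \eqref{eq:supp}, $(hD_z-i)^{-k}u$ is
continuous in $z$ and vanishes for $z\le0$, for all $k\ge1$. Therefore
\begin{equation}\label{eq:zero}
\T\Op(q)u=0 .
\end{equation}
The calculus gives
\begin{equation}\label{eq:comp}
\Op(e\tilde p)=\Op(e)\tilde P+\hbar\Op(a')+O_{L^2\to H^2_h}(\hbar^{N_0}),
\end{equation}
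with $a'\in\cA^{-2}$ and $\supp'a'\subset\supp'e$. With \eqref{eq:ebar},
\[
\T\Op(a)u=\Op(e^\natural)hv+\hbar\,\T\Op(a')u+O_{H_h^1}(\err).
\]
Iterating $N_0$ times proves the estimate, with $b_0=e^\natural$. Each operation
uses finitely many seminorms.

Let $\Delta>0$ and $\mu>0$. The function $q(\zeta)/\tilde p(\zeta-i\mu)$ has all
its poles in the upper half-plane, so its integral over $\R$ vanishes. Moreover
$|\tilde p(\zeta)|\le|\tilde p(\zeta-i\mu)|$. By dominated convergence,
\[
2\pi b_0=\lim_{\mu\to0^+}\int_\R\frac{a(\zeta)}{\tilde p(\zeta-i\mu)}\,d\zeta .
\]
For real $a$, the imaginary part of this limit is
$\pi\sum_\pm a(\zeta^\pm)/\partial_\zeta\tilde p(\zeta^\pm)=\pi Ja$.
\end{proof}

\subsection{A G\aa rding inequality at the boundary}
We have no information on the sign of $\Im b_0$ where $\Delta<0$. The next lemma
shows that none is needed. Let $\mathsf c\in C_c^\infty(T^*O'\setminus0)$, let
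$K'$ be a compact subset of the interior of $\{\mathsf c=1\}$, and set
\[
V=\|\Op(\mathsf c)hv\| .
\]
Fix a real $\chi_0\in C^\infty(\R)$ equal to $1$ on $]-\infty,-2]$ and to $0$ on
$[-1,+\infty[$.

\begin{lemma}\label{lem:gard}
There is $\delta\in]0,\eps/4]$, depending only on $n,r,\eps$, such that the
following holds with $\lambda=h^{2\delta}$.
\begin{enumerate}
\item If $c\in C_c^\infty$ is supported in $K'$, then
\[
\|\Op(c\,\chi_0(\Delta/\lambda))hv\|\le C(\hbar^{1/2}V+\hbar^{-1/2}\err).
\]
\item If $c\in\mathcal S(1)$ is real, supported in $K'$, and nonnegative on
$\{\Delta>0\}$, then
\[
\Re(\Op(c)hv,hv)\ge-C(\lambda V^2+\hbar^{-1}\err^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
First let $\lambda\in]0,1]$ be arbitrary. The symbols below have seminorms that
grow polynomially in $1/\lambda$, and a fixed number of these is used. All
constants are thus bounded by $C\lambda^{-L}$, where $L\ge1$ depends only on
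$n,r,\eps$. We take $\delta=\eps/(4L)$, so that $\lambda^{-L}=\hbar^{-1/2}$.

(1) Where $\Delta<0$ set $\zeta^-=\zeta_0-i\sqrt{-\Delta}$. With a cutoff
$\vartheta(z)$ equal to $1$ near $0$, put
\[
q=2G\sqrt{-\Delta}\;\frac{(\zeta^--i)^2}{(\zeta-i)^2}\,
\vartheta(z)\,c\,\chi_0(\Delta/\lambda),\qquad e=q/\tilde p .
\]
On the support of $q$ one has $\tilde p\ge G(\lambda+(\zeta-\zeta_0)^2)$. The
only pole of $e$ in the lower half-plane is $\zeta^-$, and the residue formula
gives $e^\natural=c\,\chi_0(\Delta/\lambda)$. Identity \eqref{eq:zero} holds for
this $q$. By \eqref{eq:comp} and \eqref{eq:ebar},
\[
\Op(e^\natural)hv=-\hbar\,\T\Op(a')u+O(\lambda^{-L}\err),
\qquad\supp'a'\subset K'.
\]
Since $\mathsf c=1$ near $K'$, Lemma~\ref{lem:trace} gives
$\|\T\Op(a')u\|\le C\lambda^{-L}(V+\err)$. This proves (1).

(2) As $\Delta$ is nondegenerate and $\theta\ne0$ on $K'$, the gradient
$\nabla_\theta\Delta$ is bounded below there. A point of $K'$ with
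$\Delta\ge-2\lambda$ is thus at distance $O(\lambda)$, in $\theta$, from
$\{\Delta>0\}$. Hence $c\ge-C\lambda$ at such a point. Let $c'\in C_c^\infty$ be
real, equal to $1$ on $K'$, and supported in the interior of $\{\mathsf c=1\}$.
For large $C$,
\[
c+C\lambda c'^2+C\big(c'\chi_0(\Delta/\lambda)\big)^2\ge0 .
\]
Apply the sharp G\aa rding inequality for this symbol to $\Op(\mathsf c)hv$. The
error is $O(\hbar\lambda^{-L}(V+\err)^2)$, and $\hbar^{1/2}\le\lambda$. The
contribution of the last term is bounded by (1).
\end{proof}

\subsection{Operators in the original coordinates}\label{sec:back}
Let $B=b(y,hD_y)$, with $b\in\mathcal S(1)$ supported in a fixed compact set
$K\subset T^*O$. In the kernel of $B$, write
\[
y_n-\tilde y_n=z-\tilde z+\Xi\cdot(y'-\tilde y'),\qquad
\Xi=\int_0^1\nabla\phi_\ell\big(\tilde y'+t(y'-\tilde y')\big)\,dt,
\]
and substitute $\theta=\eta'+\eta_n\Xi$, $\zeta=\eta_n$. The resulting amplitude
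is compactly supported in $(\theta,\zeta)$, and its spatial derivatives of order
$k$ are $O(\ell^{-k})$. Hence, in the coordinates $(y',z)$, one has
$B=\Op(b^\flat)$ up to a smoothing operator of size $O(h^\infty)$. Viewed as a
function on phase space, $b^\flat\in b+\hbar\mathcal S(1)$ is supported in
$\supp b$. The same applies to $B^*$, with $\bar b$ in place of $b$.

After a cutoff in $z$, which does not affect $\T B$, one has
$b^\flat\in\cA^{-2}$. For small $h$, $\supp'b^\flat$ lies in any given
neighborhood of $\pi K$. Suppose that $\mathsf c=1$ near $\pi K$. The calculus
and Lemma~\ref{lem:trace} then give, for $B$ and likewise for $B^*$,
\begin{equation}\label{eq:loc}
\big\|(1-\Op(\mathsf c)^*)\,\T B\big\|_{L^2\to H^1_h}=O(h^\infty),\qquad
\|\T Bu\|_{H^1_h}\le C(V+\err).
\end{equation}

\section{Proof of the commutator estimate II: conclusion}\label{sec:II}

We take $\delta$ from Lemma~\ref{lem:gard}. Under the conditions of
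Theorem~\ref{thm:comm}, and by \eqref{eq:par},
\begin{equation}\label{eq:ideal}
h^\delta\,\I^-\subset\I,\qquad \hbar^{-1}\err\in\I .
\end{equation}
The cutoff $\mathsf c$ is always chosen with support in weakly regular points,
so that $V\in\I^-$.

\subsection{Elliptic points}
Let $c$ be supported near a weakly regular elliptic point. For small $h$ one has
$\chi_0(\Delta/\lambda)=1$ on $\supp c$. Lemma~\ref{lem:gard}(1) and
\eqref{eq:ideal} show that the point is regular.

Let $p(\rho)\ne0$ and let $a\in C_c^\infty$ be supported near $\rho$. The
elliptic parametrix gives $\Op(a)=\Op(e)\tilde P+O(\hbar^{N_0})$, with
$e\in\mathcal S(1)$ supported in $\supp a$. Insert \eqref{eq:flat} and use the
adjoint of the first bound in \eqref{eq:loc}. One finds
\[
\|\Op(a)u\|\le Ch^{1/2}(V+\err),
\]
where one may take $\mathsf c=0$ if $\rho$ is not above $\partial\cL$. This
proves Theorem~\ref{thm:comm}(1).

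\subsection{The commutator identity}
Let $a,a_j,c_j$ be as in Theorem~\ref{thm:comm}(2). Choose $\mathsf c=1$ near
$\pi\supp a$ and near the supports of $c_0,c_1$. Choose
$\mathsf a\in C_c^\infty$, supported in weakly regular points, equal to $1$ near
the supports of $a,a_0,a_1$. Set
\[
U=\|\Op(\mathsf a)u\|,\qquad \mathcal R=h^\delta(U+V)+\hbar^{-1}\err .
\]
In case (B) we add to $\mathcal R$ a term $o(h)$, which arises below. By
\eqref{eq:ideal}, $\mathcal R\in\I$. Note that
$\hbar(U^2+V^2)+\err(U+V+\err)\le C\mathcal R^2$.

Set $A=\frac12(\Op(a)+\Op(a)^*)$, in the original coordinates. As $A$ and
$\tilde P_0$ are symmetric,
$([\tilde P_0,A]u,u)=2i\Im(Au,\tilde P_0u)$. With \eqref{eq:smooth} this gives
\begin{multline}\label{eq:id}
\frac ih([\tilde P_0,A]u,u)-2\Im(Au,\Op(p_1)u)
+2\Im\big((Au)(\cdot,\phi),hv\big)\\=-2\Im(Au,hf+R).
\end{multline}

\subsection{Interior terms}
One has $\nabla_y\tilde p\in\mathcal S(\jp\eta^2)$. The terms of order $k$ in the
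expansion of $h^{-1}[\tilde P_0,A]$ are therefore $O(\hbar^{k-1})$, and they are
supported in $\supp a$. The first two terms of \eqref{eq:id} thus add up to
\begin{equation}\label{eq:inside}
\Re\big(\Op(H_{\tilde p}a+2a\Im p_1)u,u\big)+O(\mathcal R^2).
\end{equation}

Consider the right-hand side of \eqref{eq:id}. The term with $f$ is
$O(h^\infty)$. In case (A), one has $|(Au,R)|\le C\err(U+\err)$ by
\eqref{eq:smooth}. In case (B), $hR=\mathsf Qu$, where
$\mathsf Q=hD_jk^{jl}hD_l$ is symmetric and $k=g_\ell-g$ tends to $0$ in
$W^{1,\infty}$. Schur's lemma gives $\|[k,A]\|\le Ch\|\nabla k\|_{L^\infty}$, and
$[hD_j,A]=O(h)$. Therefore
\[
2h\,|\Im(Au,R)|=|([\mathsf Q,A]u,u)|=o(h)\,\|u\|_{H_h^1}^2=o(h^3).
\]
In both cases the right-hand side of \eqref{eq:id} is $O(\mathcal R^2)$.

\subsection{Boundary term and end of the proof}
Taylor's formula, \eqref{eq:beta}, and \eqref{eq:par} give
\[
(Au)(\cdot,\phi)=\sum_{j<N_0}\frac{\beta^j}{j!}\,\T(h\partial_n)^jAu
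+O_{H^1_h}(\hbar^{N_0}h^{-1/2}).
\]
Here we may enlarge $N_0$, so that the remainder contributes $O(\err^2)$ to
\eqref{eq:id}. For $j\ge1$, estimates \eqref{eq:beta} and \eqref{eq:loc} yield
\[
\big|\big(\beta^j\,\T(h\partial_n)^jAu,hv\big)\big|
\le C\,\frac{\ell^r}h\,(V+\err)\,h^{1-\sigma}=C\err(V+\err).
\]
For $j=0$, the first bound in \eqref{eq:loc} allows one to replace $hv$ by
$\Op(\mathsf c)hv$, whose norm is $V$. We then apply Lemma~\ref{lem:trace} to the
symbol of $A$ in the coordinates $(y',z)$, whose leading term is $a$. This gives
\begin{equation}\label{eq:outside}
2\Im\big((Au)(\cdot,\phi),hv\big)=\Re\big(\Op(2\Im b_0)hv,hv\big)+O(\mathcal R^2),
\end{equation}
with $2\Im b_0=Ja$ on $\{\Delta>0\}$.

By \eqref{eq:id}, the main terms of \eqref{eq:inside} and \eqref{eq:outside} add
up to $O(\mathcal R^2)$. By \eqref{eq:int}, the sharp G\aa rding inequality
applies to $a_1^2-a_0^2-H_{\tilde p}a-2a\Im p_1$ and the function
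$\Op(\mathsf a)u$. By \eqref{eq:bd}, Lemma~\ref{lem:gard}(2) applies to
$c_1^2-c_0^2-2\Im b_0$. Adding these two inequalities, we obtain
\[
\|\Op(a_0)u\|^2+\|\Op(c_0)hv\|^2
\le\|\Op(a_1)u\|^2+\|\Op(c_1)hv\|^2+C\mathcal R^2 .
\]
The square root of the right-hand side belongs to $\I$. This completes the proof
of Theorem~\ref{thm:comm}.\qed

\end{document}
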